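\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\cp}{\mathbb{C}}
\newcommand{\rp}{\mathbb{R}}
\newcommand{\qp}{\mathbb{Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{lem}{Lemma}
\newtheorem{thr}{Theorem}
\newtheorem{rem}{Remark}

\newenvironment{preuve}
{\noindent{\textit{Proof. }}}
{\hfill$\square$\par\medskip}

\title{An interpolation theorem for algebraically integrable bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve Arnold's problem on algebraically integrable bodies in dimension three, and for convex bodies with $C^1$ boundary in every odd dimension: the boundary of such a body consists of ellipsoids. The proof interpolates the tangent hyperplanes by means of their traces, following Wood and Weimann.
\end{abstract}

\section{Introduction}

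Let $K\subset\rp^n$ be a body, that is, a non-empty compact set which is the closure of its interior. For $\omega\in\rp^n\setminus\{0\}$ and $t\in\rp$, put
$$
V(\omega,t):=\vol\{x\in K,\ \omega\cdot x\le t\},\qquad A(\omega,t):=\partial_tV(\omega,t).
$$
Up to the factor $|\omega|$, the function $A$ is the area of the hyperplane sections of $K$. The body is \emph{algebraically integrable} if $F(\omega,t,V(\omega,t))\equiv0$ for some non-zero polynomial $F$. It is \emph{smooth} if it is a $C^\infty$ submanifold with boundary. Arnold (\cite{Ar}, Problem 1987-14) raised the following problem:
\vskip 1mm
\noindent
{\it Is there any smooth algebraically integrable body, apart from those bounded by ellipsoids in odd dimension?}
\vskip 1mm
\noindent
The ball of $\rp^3$ is integrable by Archimedes' formula, while Lemma XXVIII of Newton's \emph{Principia} excludes smooth plane ovals. Vassiliev \cite{V2} proved that no smooth body is algebraically integrable when $n$ is even. For odd $n$ he found strong obstructions by Picard--Lefschetz theory \cite{V1}. He also proposed non-convex examples for $n\ge5$, namely tubes around spheres \cite{V3}. The known characterizations of ellipsoids prescribe the form of the function $A$. The basic one is the following (see also \cite{Ag1}).

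\begin{thr} (Koldobsky, Merkurjev and Yaskin, \cite{KMY})
Let $n$ be odd and let $K$ be smooth and convex. If the functions $A(\omega,\cdot)$ are polynomials of bounded degree on their supports, then $K$ is an ellipsoid.
\end{thr}

Agranovsky \cite{Ag2} extended this to algebraic functions whose equation has no real singular points. We refer to \cite{ABKVY} for a survey. To our knowledge, Arnold's problem has remained open for $n=3$, and for convex bodies in every odd dimension $n\ge3$. We settle both cases here.
\vskip 2mm

Our approach comes from the interpolation theorem of Wood \cite{Wo} and its toric version due to Weimann \cite{We}. There, $N$ germs of hypersurfaces are cut by a moving curve. One shows that the trace of the $l$-th power of a coordinate is a polynomial of degree at most $l$ in suitable parameters of the curve. Newton's formulae then produce an algebraic hypersurface which contains the germs and meets the curve nowhere else. We apply this scheme in the dual space.

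Let $K$ be smooth, with boundary $M$. Call $\omega$ \emph{regular} if $\omega\cdot x$ is a Morse function on $M$ with pairwise distinct critical values $h_1(\omega)<\cdots<h_N(\omega)$. The germs $t=h_j(\omega)$ are the branches of the dual hypersurface of $M$ along the pencil of parallel hyperplanes defined by $\omega$. Their traces are the functions
$$
\omega\longmapsto\sum_{j=1}^Nh_j(\omega)^l,\qquad l\ge1.
$$

We need much less than algebraic integrability. Call $\omega$ an \emph{algebraic direction} if there is a finite subset of $\rp$ such that, on each complementary interval, $A(\omega,\cdot)$ is analytic and algebraic over $\cp(t)$. Nothing is required of the dependence on $\omega$. If $K$ is algebraically integrable, then $F(\omega,\cdot,\cdot)\not\equiv0$ for almost every $\omega$, so almost every direction is algebraic. Below, negligible means of Lebesgue measure zero.

\begin{thr}
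Let $n\ge3$ be odd and let $K$ be a smooth body whose set of algebraic directions is not negligible. Then almost every direction is algebraic, and $M$ has no rational homology in odd degrees. Moreover, with $N=\dim H_*(M,\qp)$, there is a real homogeneous polynomial $P$ of degree $N$ such that
$$
P(\omega,t)=\prod_{j=1}^N\bigl(t-h_j(\omega)\bigr)
$$
for every regular $\omega$.
\end{thr}

Thus the topology of $M$ fixes the degree of the interpolating hypersurface. For a sphere this degree is two, which leads to our main result.

\begin{thr}
Let $n\ge3$ be odd and let $K$ be a smooth body. Suppose that $n=3$, or that every component of $M$ has the rational homology of a sphere. The following conditions are equivalent:
\begin{itemize}
\item[(a)] $K$ is algebraically integrable;
\item[(b)] the set of algebraic directions of $K$ is not negligible;
\item[(c)] every component of $M$ is an ellipsoid.
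\end{itemize}
\end{thr}

The hypothesis holds if $K$ is convex, or merely contractible, so Theorem 3 contains Theorem 1. It cannot be dropped, since Vassiliev's tubes are algebraically integrable (see Remark 2). Together with \cite{V2}, this answers Arnold's question in every dimension $n\ge2$: \emph{a smooth algebraically integrable body with connected boundary, other than an ellipsoid, exists if and only if $n$ is odd and $n\ge5$.}

For convex bodies, smoothness can be almost entirely removed.

\begin{thr}
Let $n\ge3$ be odd and let $K$ be an algebraically integrable convex body. Suppose that $\partial K$ is of class $C^1$, or that $K$ is strictly convex, or that some non-empty open part of $\partial K$ is of class $C^2$ with non-zero Gauss curvature. Then $K$ is an ellipsoid.
\end{thr}

Some such assumption is needed, because polytopes are algebraically integrable. We do not classify the smooth integrable bodies of non-trivial topology in dimension $n\ge5$. For those, Theorem 2 only gives necessary conditions.
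\vskip 2mm

In \cite{We}, the degrees of the traces are bounded by means of a shock wave equation. Here we use instead the fact that the moments of $A(\omega,\cdot)$ are polynomials in $\omega$. This fact also underlies \cite{KMY} and Boman's characterization of ellipsoids \cite{Bo}. The generating series of the moments is a Cauchy integral of an algebraic function, of the kind studied in \cite{PRY}. The new point is that the $h_j(\omega)$ are exactly its logarithmic singularities, and that these can be recognized algebraically. They are therefore respected by the field automorphisms of $\cp$.
\vskip 2mm

Theorems 2, 3 and 4 are proved in Sections 2, 3 and 4 respectively.

\section{Proof of Theorem 2}

In the first two subsections, $K$ is an arbitrary body and $n$ may have either parity.

\subsection{Logarithmic points}

Let $G\in t^{-1}\cp[[t^{-1}]]$ converge for large $|t|$. We call $G$ \emph{admissible} if there is an operator
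$$
L=p_r\partial_t^r+\cdots+p_0,\qquad p_i\in\cp[t],\quad p_r\ne0,\quad r\ge1,
$$
such that $LG\in\cp(t)$ and the equation $Ly=0$ has $r$ linearly independent algebraic solutions. Then $G$ can be continued along every path which avoids the zeros of $p_r$ and the poles of $LG$. All its determinations solve the equation $Ly=LG$.

A Puiseux series at $a\in\cp$ is a Laurent series in some $(t-a)^{1/m}$, with finitely many negative powers.

\begin{lem}
Let $G$ be admissible and let $a\in\cp$. The following are equivalent:
\begin{itemize}
\item[(i)] some determination of $G$ near $a$ is a convergent Puiseux series at $a$;
\item[(ii)] every determination of $G$ near $a$ is a convergent Puiseux series at $a$;
\item[(iii)] the equation $Ly=LG$ has a formal Puiseux solution at $a$.
\end{itemize}
\end{lem}
\begin{preuve}
Clearly (ii) implies (i), and (i) implies (iii). Expand a basis of algebraic solutions of $Ly=0$ as convergent Puiseux series $y_1,\ldots,y_r$ at $a$. By variation of constants, the solutions of $Ly=LG$ are the sums $\sum c_iy_i$ with $c_i'=z_i$. Here the $z_i$ are convergent Puiseux series, obtained from the $y_i$ and $LG/p_r$ by Cramer's rule.

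This description is valid both for holomorphic solutions on a small slit disc and in the field of formal Puiseux series. If (iii) holds, each $z_i$ is the derivative of a formal Puiseux series, so it has no term in $(t-a)^{-1}$. Its primitives are then convergent Puiseux series, which gives (ii).
\end{preuve}

The points where these conditions fail will be called the \emph{logarithmic points} of $G$. They form a finite set $\Lambda(G)$, which by (i) does not depend on $L$. Condition (i) also gives
\begin{equation}\label{disc}
G\ \text{converges for}\ |t|>\rho\quad\Longrightarrow\quad\Lambda(G)\subset\{|t|\le\rho\}.
\end{equation}

Let $\sigma$ be a field automorphism of $\cp$, acting on coefficients, and suppose that $G^\sigma$ also converges for large $|t|$. Any extension of $\sigma$ to the algebraic closure of $\cp(t)$ which fixes $t$ commutes with $\partial_t$. So $L^\sigma$ has a basis of algebraic solutions, and $L^\sigma G^\sigma=(LG)^\sigma$ is rational. Furthermore, $\sigma$ maps the formal Puiseux series at $a$ bijectively onto those at $\sigma(a)$, and commutes with derivation. By (iii),
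\begin{equation}\label{galois}
G^\sigma\ \text{is admissible}\qquad\text{and}\qquad\Lambda(G^\sigma)=\sigma(\Lambda(G)).
\end{equation}

Choose $R$ such that $|x|\le R$ on $K$. For every \emph{complex} vector $\omega$, the series
$$
G_\omega(t):=\int_K\frac{dx}{t-\omega\cdot x}=\sum_{l\ge0}t^{-l-1}\int_K(\omega\cdot x)^l\,dx
$$
converges for $|t|>R|\omega|$. If $\omega\ne0$ is real, then $G_\omega(t)=\int A(\omega,s)(t-s)^{-1}ds$.

\begin{lem}
Let $\omega\in\rp^n\setminus\{0\}$. The series $G_\omega$ is admissible if and only if $\omega$ is an algebraic direction. In that case $\Lambda(G_\omega)\subset\rp$. If moreover $A(\omega,\cdot)$ is given to the left and to the right of a real point $a$ by convergent power series $A_-$ and $A_+$ centred at $a$, then $a\in\Lambda(G_\omega)$ if and only if $A_+\ne A_-$.
\end{lem}
\begin{preuve}
For a compactly supported distribution $u$ on $\rp$, put $\mathcal Cu(t)=\langle u,(t-s)^{-1}\rangle$. We have
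$$
\mathcal C(u')=(\mathcal Cu)',\qquad\mathcal C(su)=t\,\mathcal Cu-\langle u,1\rangle.
$$
So $L\,\mathcal Cu-\mathcal C(Lu)$ is a polynomial for every operator $L$ with polynomial coefficients. Up to a constant factor, $u$ is the jump of $\mathcal Cu$ across $\rp$. Hence $\mathcal Cu$ is rational exactly when $u$ has finite support. Writing $A=A(\omega,\cdot)$, we see that $LG_\omega$ is rational if and only if the distribution $LA$ has finite support.

If $G_\omega$ is admissible, then $A$ solves $Ly=0$ outside a finite set, so $\omega$ is algebraic. Conversely, let $\omega$ be algebraic. The algebraic functions which represent $A$, together with their conjugates over $\cp(t)$, span a finite-dimensional complex vector space. The monic operator with this kernel is a quotient of Wronskians. Its coefficients are Galois invariant, hence rational. Clearing denominators, we get an operator $L$ for which $LA$ has finite support.

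The function $G_\omega$ is holomorphic on $\cp\setminus\rp$, so $\Lambda(G_\omega)\subset\rp$. Finally, write $A_\pm(s)=A_\pm(t)+(A_\pm(s)-A_\pm(t))$ in the part of the integral near $a$. On a small upper half-disc centred at $a$, this gives
$$
G_\omega(t)=\bigl(A_+(t)-A_-(t)\bigr)\log(t-a)+(\text{a function holomorphic at }a).
$$
This is a Puiseux series if and only if $A_+=A_-$.
\end{preuve}

\subsection{Traces of the logarithmic points}

Let $k_0\subset\rp$ be the countable field generated by the moments $\int_Kx^\alpha dx$. Call $\omega\in\cp^n$ \emph{generic} if its coordinates are algebraically independent over $k_0$. The other points lie in a countable union of algebraic hypersurfaces. So generic points are dense in $\cp^n$, and almost every real point is generic.

We use two standard facts. An isomorphism between countable subfields of $\cp$ extends to an automorphism of $\cp$. A countable subfield $k$ is the fixed field of $\operatorname{Aut}(\cp/k)$.

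\begin{lem}
Suppose that one generic real direction $\omega^0$ is algebraic. Then $G_\omega$ is admissible for every generic $\omega\in\cp^n$. Moreover, there is a real homogeneous polynomial $P$ such that
$$
P(\omega,t)=\prod_{a\in\Lambda(G_\omega)}(t-a)
$$
for every generic $\omega\in\cp^n$.
\end{lem}
\begin{preuve}
The coefficients of $G_\omega$ are polynomials in $\omega$ over $k_0$. Hence
$$
(G_\omega)^\sigma=G_{\sigma(\omega)}\qquad\text{for all }\sigma\in\operatorname{Aut}(\cp/k_0),
$$
and both series converge. Every generic $\omega$ is of the form $\sigma(\omega^0)$. By Lemma 2 and (\ref{galois}), $G_\omega$ is then admissible, and $\Lambda(G_\omega)=\sigma(\Lambda(G_{\omega^0}))$. In particular the cardinality $N$ of this set does not depend on the generic point $\omega$. Define the traces
$$
Tr_l(\omega):=\sum_{a\in\Lambda(G_\omega)}a^l,\qquad l\ge1.
$$
They satisfy $Tr_l(\sigma(\omega^0))=\sigma(Tr_l(\omega^0))$.

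Taking for $\sigma$ the automorphisms which fix $k_0(\omega^0)$, we find that $Tr_l(\omega^0)$ belongs to this field. So $Tr_l(\omega^0)=T_l(\omega^0)$ for a rational function $T_l$ with coefficients in $k_0$. Taking now $\sigma$ arbitrary, we get $Tr_l(\omega)=T_l(\omega)$ for every generic $\omega$. By (\ref{disc}),
$$
|T_l(\omega)|\le NR^l|\omega|^l
$$
on a dense subset of $\cp^n$, hence wherever $T_l$ is defined. By Riemann's extension theorem $T_l$ is entire. Cauchy's estimates, on large and on small spheres, show that it is a homogeneous polynomial of degree $l$.

Newton's formulae now express the $l$-th elementary symmetric function of the points of $\Lambda(G_\omega)$ as a real homogeneous polynomial of degree $l$ in $\omega$. Up to sign, these are the coefficients of $P$.
\end{preuve}

\subsection{Tangent hyperplanes}

Let now $K$ be smooth and $n=2k+1\ge3$. By Sard's theorem for the Gauss map, $\omega\cdot x$ is a Morse function on $M$ for $\omega$ in an open set of full measure. On this set the critical points $x_j(\omega)$ are locally smooth functions of $\omega$, and the critical values satisfy $\nabla h_j=x_j$. Two critical values can therefore agree only along a hypersurface. So the regular directions form an open set of full measure.

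The parity condition in the next lemma is known (see \cite{V1}). We include the proof because we also need the exact form of the singularities.

\begin{lem}
Let $\omega$ be regular. Then $A(\omega,\cdot)$ is $C^\infty$ outside $\{h_1,\ldots,h_N\}$. If $\omega$ is also algebraic, then:
\begin{itemize}
\item[(i)] all the critical points of $\omega\cdot x$ on $M$ have even index;
\item[(ii)] on each side of any real point $a$, the function $A(\omega,\cdot)$ is a convergent power series, and the two series differ exactly when $a$ is one of the $h_j$.
\end{itemize}
\end{lem}
\begin{preuve}
Write $A=A(\omega,\cdot)$. Let $\nu$ be the outer normal of $M$ and $q_j$ the index of $x_j$. The divergence theorem gives
$$
\widehat A(\lambda)=\int_Ke^{-i\lambda\omega\cdot x}dx=\frac{i}{\lambda|\omega|^2}\int_Me^{-i\lambda\omega\cdot x}\,(\omega\cdot\nu)\,dS,
$$
and $\omega\cdot\nu\ne0$ at the critical points. The Hessian at $x_j$ has signature $2k-2q_j$, and
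$$
|\lambda|^{-k}e^{-i\pi(2k-2q_j)\sgn(\lambda)/4}=(-i)^{k-q_j}\lambda^{-k}(\sgn\lambda)^{q_j}.
$$
The stationary phase formula (\cite{Ho}, Theorem 7.7.5) therefore yields
$$
\widehat A(\lambda)\sim\sum_{j=1}^Ne^{-i\lambda h_j}(\sgn\lambda)^{q_j}\sum_{l\ge k}c_{jl}\,\lambda^{-l-1},\qquad c_{jk}\ne0,
$$
with the same coefficients for $\lambda\to+\infty$ and $\lambda\to-\infty$.

Let $H$ be the Heaviside function and let $\beta\in C_c^\infty(\rp)$. The Fourier transform of $\beta H$ has the expansion $\sum_l\beta^{(l)}(0)(i\lambda)^{-l-1}$. That of $\beta(s)\log|s|$ has the same expansion multiplied by $-i\pi\sgn\lambda$. Put $\theta_j=H$ if $q_j$ is even, and $\theta_j=\log|\cdot|$ if $q_j$ is odd. By Borel's lemma there are $\beta_j\in C_c^\infty(\rp)$, vanishing at $0$ to order exactly $k$, such that
$$
A(t)-\sum_{j=1}^N\beta_j(t-h_j)\,\theta_j(t-h_j)
$$
has a rapidly decreasing Fourier transform. This difference is thus $C^\infty$, which proves the first assertion.

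Let $\omega$ be algebraic. On each side of any real point, $A$ is then a convergent Puiseux series. If $q_j$ were odd, we would have
$$
A^{(k)}(h_j+s)=\beta_j^{(k)}(0)\log|s|+O(1),
$$
which is impossible for a Puiseux series. This proves (i).

It follows that $A$ is $C^\infty$ up to any real point $a$, from either side. So its two Puiseux series at $a$ are power series. Their difference is the Taylor series of $\beta_j$ if $a=h_j$, and is zero otherwise.
\end{preuve}

We can now prove Theorem 2. Since the algebraic directions are not negligible, one of them is generic, and Lemma 3 applies. Let $\omega$ be real, generic and regular. Then $G_\omega$ is admissible, so $\omega$ is algebraic by Lemma 2. Lemmas 2 and 4 give
$$
\Lambda(G_\omega)=\{h_1(\omega),\ldots,h_N(\omega)\}.
$$
Thus $P(\omega,t)=\prod(t-h_j(\omega))$, and this extends by continuity to all regular directions.

All the indices being even, the cell complex given by Morse theory \cite{Mi} has cells of even dimension only. So $M$ has no homology in odd degrees, and the number of critical points on each component of $M$ is the total Betti number of that component. In particular $N=\dim H_*(M,\qp)$. \hfill$\square$

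\begin{rem}
The proof uses a single algebraic direction, provided it is generic. An arbitrary direction would not do: the axis of a body of revolution with algebraic profile is an algebraic direction.
\end{rem}

\section{Proof of Theorem 3}

We use the basic properties of semialgebraic sets, for which we refer to \cite{BCR}. A semialgebraic function satisfies a non-trivial polynomial equation. Conversely, a continuous function on an open semialgebraic set which satisfies such an equation is semialgebraic. Indeed, we may take the equation reduced. On each of the finitely many components where its discriminant and leading coefficient do not vanish, the function is one of the ordered real roots, and its graph is the closure of these pieces. Recall also that a semialgebraic function of class $C^\infty$ is analytic (\cite{BCR}, Proposition 8.1.8).

Each component $M_i$ of $M$ bounds a smooth body $K_i$, and
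\begin{equation}\label{signs}
\mathbf 1_K=\sum_i\varepsilon_i\mathbf 1_{K_i}\quad\text{almost everywhere, with }\varepsilon_i=\pm1.
\end{equation}
We have seen in the introduction that (a) implies (b).

\subsection{Direct implication}

Assume (b). If $n=3$, every $M_i$ is a sphere, because $H_1(M,\qp)=0$ by Theorem 2. So in all cases it suffices to show that a component $M_0$ with the rational homology of a sphere is an ellipsoid.

Suppose first that $M=M_0$. Then $N=2$, and we can write
$$
P(\omega,t)=(t-\ell(\omega))^2-Q(\omega)
$$
with $\ell$ linear and $Q$ quadratic. For regular $\omega$, and by continuity for all $\omega$, the roots of $P$ are
$$
h^-(\omega):=\min_K\,\omega\cdot x\qquad\text{and}\qquad h^+(\omega):=\max_K\,\omega\cdot x.
$$
Since $K$ has interior points, $Q$ is positive definite. The support function $h^+=\ell+\sqrt Q$ is that of a solid ellipsoid $E$, which is therefore the convex hull of $K$. The points of $\partial E$ are extreme, so they belong to $M$. As $M$ is a connected hypersurface, $M=\partial E$.

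To treat a disconnected boundary we need the following lemma, which will serve again in Section 4.

\begin{lem}
Let $n=2k+1$ and let $K$ be a convex body. Suppose that $\omega\cdot x$ attains its minimum $a$ at a point near which $\partial K$ is analytic with non-zero Gauss curvature. Then for small $s>0$, the function $A(\omega,a+s)$ is a non-zero convergent power series in $s$.
\end{lem}
\begin{preuve}
In suitable affine coordinates we have $\omega\cdot x-a=x_n$, and $K$ is locally given by $x_n\ge u(x_1,\ldots,x_{2k})$. Here $u$ is analytic, with a non-degenerate minimum $u(0)=0$. By the analytic Morse lemma,
$$
A(\omega,a+s)=\int_{y\in\rp^{2k},\ |y|^2\le s}J(y)\,dy
$$
with $J$ analytic and positive. A monomial of odd degree in $J$ contributes zero, and a monomial of degree $2l$ contributes a multiple of $s^{k+l}$.
\end{preuve}

In the general case, we show that $K_0$ itself satisfies (b). By Section 2.3, almost every linear function has exactly two critical points on $M_0$. By the theorem of Chern and Lashof \cite{CL}, a closed connected hypersurface with this property bounds a convex body. So $K_0$ is convex. Its support function is a continuous root of $P$, hence is semialgebraic. Therefore $K_0$ is semialgebraic, and the $C^\infty$ hypersurface $M_0$ is analytic.

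Let $\omega$ be regular and algebraic for $K$. Let $A^0$ be the function $A(\omega,\cdot)$ of the body $K_0$, and let $[a,b]$ be its support. Then $A^0$ is analytic on $(a,b)$. To see this, centre the sections on the segment joining the two critical points. Their radial functions are analytic by the implicit function theorem.

By (\ref{signs}) and Lemma 4, the function $A(\omega,\cdot)-\varepsilon_0A^0$ is $C^\infty$ near $a$. Let $A_-$ and $A_+$ be the two power series of $A(\omega,\cdot)$ at $a$, both of which are algebraic. The Taylor series of $\varepsilon_0A^0$ to the right of $a$ is then $A_+-A_-$. By Lemma 5, $A^0$ equals its Taylor series there. So $A^0$ is algebraic near $a$, and by analyticity on all of $(a,b)$.

Hence almost every direction is algebraic for $K_0$. By the connected case, $M_0$ is an ellipsoid. Thus (b) implies (c).

\subsection{Converse implication}

For the ellipsoid with support function $\ell+\sqrt Q$ in $\rp^{2k+1}$, we have
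$$
V(\omega,t)=c\int_{-1}^\tau(1-u^2)^k\,du,
$$
where $c$ is a constant and $\tau$ is the point of $[-1,1]$ nearest to $(t-\ell(\omega))/\sqrt{Q(\omega)}$. This function is semialgebraic. By (\ref{signs}), the same is true for every body satisfying (c). So (c) implies (a). \hfill$\square$

\begin{rem}
For odd $n\ge5$, consider Vassiliev's tube \cite{V3}
$$
K=\{(x,y)\in\rp^3\times\rp^{n-3},\ (|x|-2)^2+|y|^2\le1\},
$$
whose boundary is diffeomorphic to $S^2\times S^{n-3}$. We check that it is algebraically integrable in the global sense used here. Let $B\subset\rp^{n-2}$ be the ball $(\rho-2)^2+|y|^2\le1$, and write $\omega=(\xi,\eta)$ with $\xi\ne0$. On the sphere $|x|=\rho$, the function $\xi\cdot x$ is uniformly distributed. Hence
$$
V(\omega,t)=\frac{2\pi}{|\xi|}\int_B\rho\,\bigl[(t-\eta\cdot y+\rho|\xi|)_+-(t-\eta\cdot y-\rho|\xi|)_+\bigr]\,d\rho\,dy.
$$
In each of the two terms, slice $B$ by the level hyperplanes of the affine function in parentheses. Let $e$ be their unit normal and $u$ their signed distance to the centre of $B$. The integral of $\rho$ over a slice is a constant multiple of $(2+ue_1)(1-u^2)^{(n-3)/2}$, which is a polynomial in $u$. So $V$ is semialgebraic. In this example $N=4$, and $P$ is the product of the four factors $t\pm2|\xi|\pm|\omega|$.
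\end{rem}

\section{Proof of Theorem 4}

The function $V$ is continuous and satisfies a polynomial equation, so it is semialgebraic. The same is then true of $h^+$, $h^-$ and $K$. Thus $\partial K$ is an analytic hypersurface outside a closed semialgebraic set of dimension at most $n-2$.

Each of the three hypotheses gives a point of the analytic part where the Gauss curvature is not zero. If $\partial K$ is $C^1$, the Gauss map is semialgebraic and onto the sphere. The non-analytic part has an image of dimension at most $n-2$, and Sard's theorem applies. If $K$ is strictly convex, the Gauss map is injective on the analytic part, so it has maximal rank somewhere. In the third case we use the density of the analytic part.

The inner normals near such a point fill a connected open cone $\Omega$. On $\Omega$ the function $h^-$ is analytic and its Hessian has rank $n-1$. Let $P$ be the polynomial of Lemma 3. By Lemmas 2 and 5, $h^-(\omega)$ is a logarithmic point of $G_\omega$ for generic $\omega\in\Omega$. So some irreducible factor $P_1\in\cp[\omega,t]$ of $P$ vanishes on the graph of $h^-$ over $\Omega$. We take $P_1$ homogeneous and monic in $t$.

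Outside the discriminant of $P_1$, its roots are holomorphic in $\omega$ and homogeneous of degree one. By irreducibility they are all analytic continuations of $h^-$. Each of them therefore has a Hessian of rank $n-1$ outside a proper analytic subset. In particular they are not linear, so $\deg P_1\ge2$. At generic real points they are logarithmic points, hence real. By continuity they are real at all real points.

\begin{lem}
Let $g$ be an analytic root of $P_1$ on a connected open set $W\subset\rp^n\setminus\{0\}$. Then $\nabla g(W)\subset\partial K$.
\end{lem}
\begin{preuve}
Take the equation of $V$ reduced, and let $\Delta(\omega,t)$ be the product of its discriminant and its leading coefficient. Since $\partial K$ is closed, it is enough to treat a dense set of points $\omega_0\in W$. So we may assume that $(\omega_0,g(\omega_0))$ is a simple root of $P_1$ and lies on no other component of $\{\Delta=0\}$.

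In the coordinates $(\omega,\,t-g(\omega))$, the roots of the equation of $V$ then form a finite unramified covering of a small complex polydisc minus the hyperplane $t-g(\omega)=0$. As $V$ is continuous and bounded, it follows that
\begin{equation}\label{puiseux}
V(\omega,g(\omega)\pm s)=\sum_{l\ge0}a_l^\pm(\omega)\,s^{l/m}
\end{equation}
for small $s>0$ and real $\omega$ near $\omega_0$. The coefficients are analytic and the convergence is uniform.

Suppose that $x_0=\nabla g(\omega_0)\notin\partial K$. For $\varphi\in C_c^\infty$ supported near $\omega_0$, put
$$
\Phi(s):=\int\varphi(\omega)\,V(\omega,g(\omega)+s)\,d\omega.
$$
The Fourier transform of $\Phi'$ is
$$
\iint\varphi(\omega)\,\mathbf 1_K(x)\,e^{-i\lambda(\omega\cdot x-g(\omega))}\,dx\,d\omega.
$$
Let $\psi\in C_c^\infty(\rp^n\setminus\partial K)$ be equal to $1$ near $x_0$. The function $\psi\mathbf 1_K$ is smooth, so its contribution decreases rapidly in $\lambda$, by integration by parts in $x$. On the support of $(1-\psi)\mathbf 1_K$, the vector $x-\nabla g(\omega)$ is bounded away from zero for $\omega$ in a small neighbourhood $W_0$ of $\omega_0$. If $\varphi$ is supported in $W_0$, this second contribution also decreases rapidly, by integration by parts in $\omega$.

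Thus $\Phi$ is $C^\infty$ for every $\varphi\in C_c^\infty(W_0)$. Comparing with (\ref{puiseux}), we find on $W_0$ that $a_l^\pm=0$ unless $m$ divides $l$, and that $a_{mj}^-=(-1)^ja_{mj}^+$ for all $j$. So $V(\omega,\cdot)$ is analytic at $g(\omega)$ for every $\omega\in W_0$. By Lemma 2, $g(\omega)$ is then not a logarithmic point of $G_\omega$. For generic $\omega\in W_0$ this contradicts $P(\omega,g(\omega))=0$.
\end{preuve}

Let $g$ be such a root, and let $\omega\in W$ be a point where its Hessian has rank $n-1$. By Lemma 6, $\nabla g$ maps a neighbourhood of $\omega$ onto a piece of smooth hypersurface contained in $\partial K$. By Euler's relation, the point $x=\nabla g(\omega)$ satisfies $\omega\cdot x=g(\omega)$, and $\omega$ is normal to this piece at $x$.

A supporting hyperplane of $K$ at $x$ leaves the piece on one side, so it is tangent to it. It is therefore the hyperplane $\{y,\ \omega\cdot y=g(\omega)\}$, and $g(\omega)$ equals $h^-(\omega)$ or $h^+(\omega)$.

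So for a dense set of real $\omega$, the roots of $P_1(\omega,\cdot)$ are simple and belong to $\{h^-(\omega),h^+(\omega)\}$. Since $\deg P_1\ge2$, we obtain by continuity
$$
P_1(\omega,t)=(t-h^-(\omega))(t-h^+(\omega))\qquad\text{for all }\omega\in\rp^n.
$$
As in Section 3.1, it follows that $h^+=\ell+\sqrt Q$, with $\ell$ linear and $Q$ a positive definite quadratic form. The convex body $K$ is an ellipsoid. \hfill$\square$

\end{document}
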